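\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Multiplicities in one topological type]{Arbitrarily many multiplicities in one topological type of singularities in $\CC^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the embedded topological type of an isolated hypersurface singularity does not determine the multiplicity even approximately. In every fixed dimension $n\ge4$, one topological type can contain germs of arbitrarily many different multiplicities, and the ratio of two of them can be arbitrarily close to $2$. The examples are polynomials $g(xy,z)+x^{D^2}+y^D+w^D$. Their Seifert forms are compared by means of a two-variable Alexander polynomial attached to the plane curve $g$.
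\end{abstract}
\maketitle

\section*{Introduction}
Two hypersurface germs in $\CC^n$ have the same \emph{topological type} if a germ of homeomorphism of $(\CC^n,0)$ carries one to the other. Zariski \cite{Z} asked whether such germs have the same multiplicity. For isolated singularities, the multiplicity is constant in $\mu$-constant families \cite{BP}, and it is an invariant of the embedded contact type of the link \cite{Mc}. The question itself was recently answered in the negative. There are equivalent germs of multiplicities $2$ and $3$ in some large dimension \cite{O1}, and of multiplicities $4$ and $5$ in $\CC^4$ \cite{O2}.

In both examples the multiplicities differ by one. They leave open the following quantitative form of Zariski's question.

\begin{question}
Fix $n$. Is the number of multiplicities occurring in one topological type in $\CC^n$ bounded? Does the ratio of the multiplicities of two equivalent germs tend to $1$ as the multiplicities grow?
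\end{question}

We answer both parts in the negative for all $n\ge4$.

\begin{theorem}\label{main}
Let $n\ge4$. Among the polynomials in $\ZZ[x_1,\dots,x_n]$ with an isolated singularity at the origin there are
\begin{itemize}
\item[(i)] for every $r$, polynomials $f_0,\dots,f_r$ of the same topological type with pairwise different multiplicities;
\item[(ii)] for every $\varepsilon>0$, polynomials $f_0,f_1$ of the same topological type and of arbitrarily large multiplicity with $\mult f_1>(2-\varepsilon)\mult f_0$.
\end{itemize}
\end{theorem}

We take a plane curve $g(\psi,z)$ and substitute $\psi=xy$. The multiplicity of the result can depend on the choice of the line $\psi=0$. The Seifert form depends on this line through a twisting operator $\sigma$ on the homology of the Milnor fiber of $g$, and through some finite gluing data. The term $x^{D^2}$ makes the gluing data irrelevant. The term $w^D$ makes the forms involved indefinite, so that only the eigenvalues of $\sigma$ matter. It then remains to find a curve with several lines which give the same eigenvalues and different multiplicities.

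The idea of adding powers of new variables to germs with isomorphic Seifert forms is known from \cite{DM,KP}. The closest earlier work is \cite{O1,O2}. Both papers construct isometries prime by prime and combine them by strong approximation, as we do, and the ambient spaces in \cite{O2} are also fibered in conics. The examples of \cite{O2} come from two particular maps of degree four. The new ingredients here are the general criterion of Theorem~\ref{iso} and the curves of Section~\ref{curves}. We do not treat $n=3$, and we do not know whether the constant $2$ is optimal for $n=4$.

Section~\ref{seifert} fixes conventions on Seifert forms. The operator $\sigma$ is defined in Section~\ref{marked}. Section~\ref{conic} describes the Seifert form of $g(xy,z)+x^N+y^D$, and Section~\ref{arith} contains the arithmetic. The curves are constructed in Section~\ref{curves}, Theorem~\ref{main} is proved in Section~\ref{mults}, and Section~\ref{ex} gives an explicit pair.

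\section{Seifert lattices}\label{seifert}
\begin{definition}
A \emph{Seifert lattice} of sign $\epsilon=\pm1$ is a free $\ZZ$-module of finite rank with a unimodular bilinear form $L$. Its \emph{monodromy} $t$ is defined by $L(u,v)=\epsilon L(tv,u)$.
\end{definition}

The monodromy is an isometry and commutes with all isometries. The left and right orthogonal complements of a $t$-invariant submodule coincide. A $t$-equivariant map $X$ between lattices of the same sign has an adjoint, defined by $L(Xu,v)=L(u,X^*v)$, and $X^{**}=X$.

Let $f$ be an isolated singularity in $n$ variables with Milnor ball $\mathbb B$. The groups
\[
H_f(\theta)=H_n\bigl(\mathbb B,\ \mathbb B\cap\{\re(e^{-i\theta}f)>0\}\bigr)
\]
form a local system on $\RR/2\pi\ZZ$, and $H_f=H_f(0)$ is the Milnor lattice. Let $u,v\in H_f$ and let $\eta>0$ be small. Represent $u$ by a chain in $\{\re f>-\eta/2\}$ with boundary in $\{\re f>\eta/2\}$. Transport $v$ to $H_f(\pi)$ and represent it in the same way, with $-f$ in place of $f$. The intersection number $L(u,v)$ of these chains is the Seifert form, up to conventions depending only on $n$. It makes $H_f$ a Seifert lattice of sign $(-1)^n$, whose monodromy is that of the local system. We write $B_k=H_{x^k}$.

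We use the following facts.
\begin{itemize}
\item[(F1)] For a sum in disjoint variables, $H_{f+f'}\cong H_f\otimes H_{f'}$. The monodromy is the tensor product. So is the form, up to a sign depending only on the numbers of variables \cite{Sa}.
\item[(F2)] For $n\ge4$, isolated singularities with isometric Seifert lattices have the same topological type \cite{Du,Ka}.
\item[(F3)] The spectrum of $f$ is a multiset of exponents $\alpha\in(0,n)$ such that the $e^{2\pi i\alpha}$ are the eigenvalues of $t$. Exponents add in sums as in (F1). A reducible plane curve $g$ has the exponent $1$ and an exponent $\alpha_0\le2/\mult g$ (see \cite{AGV}).
\item[(F4)] Suppose that $t$ has finite order. On each eigenspace, a scalar multiple of $L(u,\bar v)$ is hermitian. If $\alpha$ and $\alpha+1$ are both exponents, then this form is indefinite on the eigenspaces for $e^{\pm2\pi i\alpha}$ \cite{Ne}.
\end{itemize}

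\section{Plane curves with a marked line}\label{marked}
Let $g$ be a polynomial defining a reduced plane curve germ, and let $\psi$ be a linear form. For an exceptional curve $j$ of the minimal embedded resolution of $g$, let $m_j$ and $v_j$ be the orders of $g$ and $\psi$ along it. Let $\delta_j$ be the number of points in which it meets the rest of the total transform of $g$. We call $j$ a \emph{node} if $\delta_j\ge3$ and a \emph{leaf} if $\delta_j=1$. A \emph{chain} is a path in the dual graph whose interior vertices have $\delta=2$.

\begin{definition}
The pair $(g,\psi)$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $g$ is reducible, $\mult g\ge7$, and each node is joined by a chain to at most one leaf;
\item[(b)] along every chain joining two nodes, adjacent $m_j$ are coprime;
\item[(c)] the strict transform of $Y=\{\psi=0\}$ meets the total transform of $g$ transversally at a smooth point, lying on a node $j_0$;
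\item[(d)] $m_j$ and $v_j$ are odd for every node $j$.
\end{itemize}
In the free abelian group on pairs of integers put
\[
\Delta(g,\psi)=\sum_j(\delta_j-2)\,[m_j,v_j].
\]
Two admissible pairs $(g,\psi_1)$, $(g,\psi_2)$ are \emph{matched} if they have the same $\Delta$ and the same $(m_{j_0},v_{j_0})$.
\end{definition}

The element $\Delta$ records the two-variable Alexander polynomial $\prod(t^{m_j}s^{v_j}-1)^{\delta_j-2}$, up to the factor contributed by $Y$. The number $m_0:=m_{j_0}$ is the intersection number of $g$ and $\psi$.

Let $(g,\psi)$ be admissible. Let $F$ be the Milnor fiber, $A=H_g=H_1(F)$, and $h$ the monodromy. We recall the decomposition of the fibration \cite[\S\S11, 13]{EN}. The surface $F$ is the union of pieces $F_j$, indexed by the nodes, joined by annuli. By (b) there is one annulus for each chain between nodes. So the $F_j$ are connected and are glued along a tree. On $F_j$ the parallel transport follows the fibers of a Seifert fibration. It returns to the identity when $\arg g$ has increased by $2\pi m_j$, and by then $\arg\psi$ has increased by $2\pi v_j$ along each trajectory outside $Y$. The set $F\cap Y$ is one orbit in $F_{j_0}$.

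Let $A_j\subset A_\QQ$ be spanned by the loops in $F_j\setminus Y$ along which $\psi$ has winding number zero.

\begin{proposition}\label{sigma}
\begin{itemize}
\item[(i)] If $m_j\mid D$ for all nodes $j$, then $h^D=1$ on $H_1(F,F\cap Y)$, and hence on $A$.
\item[(ii)] We have $A_\QQ=\bigoplus_jA_j$. Let $\sigma$ be the operator acting on $A_j$ as $v_j/m_j$. For matched pairs, $(h,\sigma_1)$ and $(h,\sigma_2)$ have the same joint eigenvalues, with multiplicities.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The map $h^D$ is a product of Dehn twists along separating curves. Each such curve has all of $F\cap Y$ on one side, so it has intersection number zero with every relative cycle.

(ii) For $j\ne j_0$, let $\gamma_j$ be the boundary circle of $F_j$ facing $F_{j_0}$. The part of $F$ beyond $\gamma_j$ is disjoint from $Y$, and by (a) it contains components of $\partial F$. Along each of these $\psi$ has positive winding number. So the winding number along $\gamma_j$ is nonzero, and $H_1(F_j;\QQ)$ is the sum of $\QQ\gamma_j$ and the kernel $A_j'$ of the winding number.

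Put $A'_{j_0}=H_1(F_{j_0};\QQ)$. Every class in $F_{j_0}$ has a representative with winding number zero, because we may add small loops around $F\cap Y$. Thus $A'_j$ maps onto $A_j$ for every node.

The circle $\gamma_j$ is homologous to a circle in the next piece towards $F_{j_0}$. By induction the $A_j$ span $A_\QQ$. Since $\sum\dim A_j'=1-\sum\chi(F_j)=\dim A_\QQ$, the sum is direct and $A_j\cong A_j'$.

Let $\Lambda_m$ be the representation in which $h$ permutes $m$ points cyclically. The representation $A_j$ is minus the equivariant Euler characteristic of $F_j$, with $\Lambda_1$ added if $j=j_0$. That is, apart from this term it equals $(\delta_j-2)\Lambda_{m_j}-\sum_l\Lambda_{m_l}$, where $l$ runs over the leaves joined to $j$. These leaves satisfy $v_l/m_l=v_j/m_j$. So $\Delta$ and $(m_{j_0},v_{j_0})$ determine the action of $h$ on each eigenspace of $\sigma$.
\end{proof}

\section{The singularities $g(xy,z)+x^N+y^D$}\label{conic}
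Let $(g,\psi)$ be admissible and write $g=g(\psi,z)$ in linear coordinates. Let $D$ be a sufficiently large multiple of the $m_j$ of all nodes, and let $N$ be any multiple of $D$. Put
\[
f=g(xy,z)+x^N+y^D .
\]

\begin{lemma}\label{mu}
The singularity $f$ is isolated, and $\mu(f)=(N+D)\mu(g)+m_0-1$.
\end{lemma}

\begin{proof}
Let $\tau$ parametrize a branch of the polar curve $g_z=0$. Let $p$ and $q$ be the orders of $\psi$ and $g$ in $\tau$. They are finite, and $g_\psi$ has order $q-p$. The contribution of this branch to $\mu(f)$ is the intersection number $(f_x,f_y)$ on the surface $xy=\psi(\tau)$.

We have $xf_x=\psi g_\psi+Nx^N$ and $yf_y=\psi g_\psi+Dy^D$. On the curve $Nx^N=Dy^D$, the function $\tau$ has total order $N+D$. On each branch of this curve, $\operatorname{ord}x^N/\operatorname{ord}\tau=pND/(N+D)$, which exceeds $q$ for large $D$. Hence $(xf_x,yf_y)=q(N+D)$.

Subtracting $(x,y)=p$, $(x,f_y)=p(D-1)$ and $(f_x,y)=p(N-1)$ gives $(f_x,f_y)=(q-p)(N+D)+p$. Summing over the branches with their multiplicities, we have $\sum(q-p)=\mu(g)$ and $\sum p=m_0-1$.
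\end{proof}

Let $T=A\otimes\ZZ[\ZZ/N]$, with $t(a\otimes e_l)=ha\otimes e_{l+1}$. Put $\iota(a)=a\otimes\sum_le_l$ and $W=\iota(A)$. In the next theorem, the signs do not depend on $\psi$.

\begin{theorem}\label{structure}
There is an equivariant embedding $T\subset H_f$ with the following properties.
\begin{itemize}
\item[(i)] $W$ is primitive. There is an invariant submodule $E$ on which $t^D=1$, such that $V:=W^\perp=E+T$ and $E\cap T=W$.
\item[(ii)] The form on $T$ does not depend on $\psi$, and $Q:=V/W$ is the orthogonal sum of
\[
C:=E/W\cong\pm B_{m_0}\perp\pm(A\otimes B_D)\quad\text{and}\quad T/W\cong\pm A\otimes B_N .
\]
\item[(iii)] Define $\rho:H_f\to A$ by $L(\iota a,v)=L(a,\rho v)$, so that $\rho$ identifies $H_f/V$ with $A$. Then
\[
t^N-1=\iota\,\Theta\,\rho,\qquad \Theta=\pm\bigl(N\sigma-N/D-1\bigr).
\]
The operator $\Theta$ is integral and self-adjoint.
\end{itemize}
\end{theorem}

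\begin{proof}
\emph{Step 1: a model.} By the \L ojasiewicz inequality there is $0<c<1/m_0$ such that, for all small $\eta$, the ball of radius $\eta^c$ is a Milnor ball for $g$ over the disc of radius $\eta$. Inside this ball put
\[
Z_\theta=\{|g|\le\eta,\ \re(e^{-i\theta}g)\ge-\eta/4\},\quad F_\theta=\{g=\eta e^{i\theta}\},\quad Y_\theta=Y\cap Z_\theta .
\]
The sets $Z_\theta$ and $Y_\theta$ are contractible, and $A=H_2(Z_0,F_0)$.

Let $\varpi(x,y,z)=(xy,z)$ and $\lambda=4\eta^{c/2}$. We assume $D>2/c$, so that $\lambda^D=o(\eta)$. Put
\[
U_\theta=\varpi^{-1}(Z_\theta)\cap\{|x|,|y|\le\lambda\}.
\]
For each $\zeta$ with $\zeta^N=e^{i\theta}$, attach to $U_\theta$ the \emph{ray} $\varpi^{-1}(Z_\theta)\cap\{x\in[\lambda,\eta^{1/N}]\zeta\}$. It is the product of $Z_\theta$ and an interval. Attach $D$ rays for $y$ in the same way. Let $P_\theta$ be the resulting set. Let $P'_\theta\subset P_\theta$ consist of the part over $F_\theta$ and the outer ends of the rays. For small $\eta$, the set $P_\theta$ lies in the Milnor ball of $f$, and
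\begin{equation}\label{ineq}
\re(e^{-i\theta}f)>-\eta/2\ \text{ on }P_\theta,\qquad \re(e^{-i\theta}f)>\eta/2\ \text{ on }P'_\theta .
\end{equation}
We get a map of local systems $H_3(P_\theta,P'_\theta)\to H_f(\theta)$. Put $H=H_3(P_0,P'_0)$. By \eqref{ineq}, the pull-back of $L$ to $H$ is computed by intersecting cycles in $P_0$ with cycles in $P_\pi$.

\emph{Step 2: the homology.} We omit the index $\theta=0$. Let $U_F$ be the part of $U$ over $F$. The space $U$ retracts fiberwise onto $\{|x|=|y|\}$. This is $Z\times S^1$ with the circles over $Y$ collapsed, and its quotient by a section is $S^1\wedge(Z/Y)$. Hence $U$ is contractible, $H_2(U,U_F)=A$, and $H_3(U,U_F)$ is isomorphic to
\[
E_0:=H_2(Z,F\cup Y)\cong H_1(F,F\cap Y).
\]
The isomorphism sends a relative cycle $\Gamma$ to the union $\wh\Gamma$ of the circles $|x|=|y|$ over it. We have $A\subset E_0$ and $E_0/A=H_1(Y,F\cap Y)=B_{m_0}$.

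Collapsing the rays gives $H=H_3(U,U_F\cup S)$, where $S$ is the union of $N+D$ disjoint sections of $U\to Z$. The sequence of the triple reads
\begin{equation}\label{triple}
0\to E_0\to H\to A^{N}\oplus A^{D}\xrightarrow{\ \text{sum}\ }A\to0 .
\end{equation}

The part of $P$ with $|x|\ge\lambda/2$ is the product of $Z$ and an annulus with $N$ spokes. The first homology of the second factor, relative to the ends of the spokes, is $\ZZ[\ZZ/N]$. Here $e_l$ is an arc joining consecutive ends, and $\sum e_l$ is the core circle. The cross product gives an equivariant map $T\to H$ which sends $W$ isomorphically onto $A\subset E_0$. By \eqref{triple} it is injective.

In the same way $y$ gives $T'=A\otimes\ZZ[\ZZ/D]\subset H$. Put $E=E_0+T'$ and $V=E+T$. Then $E\cap T=W$, and $t^D=1$ on $E$ by Proposition~\ref{sigma}(i). By \eqref{triple},
\[
V/W=E_0/W\oplus T'/W\oplus T/W,
\]
and $V$ is the kernel of the surjection $\rho_0:H\to A$ which adds the components in $A^N$.

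\emph{Step 3: the form.} The classes in $E_0$, $T$ and $T'$ are represented in the three disjoint regions $|x|=|y|\le\lambda/4$, $|x|\ge\lambda/2$ and $|y|\ge\lambda/2$. So these submodules are mutually orthogonal. Since $W$ lies in each of them, it is orthogonal to $V$. On $T$ and $T'$ we intersect product cycles, which gives the forms of $\pm A\otimes B_N$ and $\pm A\otimes B_D$.

For $E_0$, take $\Gamma\subset Z_0$ and $\Gamma'\subset Z_\pi$ in general position. Move $\wh\Gamma'$ by $(x,y)\mapsto(2x,y/2)$. Then it meets $\wh\Gamma$ only where $x=y=0$, that is, at the crossings of the boundary arcs $\gamma,\gamma'\subset Y$ of $\Gamma,\Gamma'$. Near a crossing we may take $\Gamma=\{\psi\ge0\}\times\gamma$ and $\Gamma'=\{\psi\ge0\}\times\gamma'$. The two cycles are then $\{y=\bar x\}\times\gamma$ and $\{y=\bar x/4\}\times\gamma'$. They meet transversally, with the sign of the crossing times a fixed sign. So $E_0/W\cong\pm B_{m_0}$.

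Finally, represent $\iota a$ by $\Gamma\times\{|x|=2\lambda\}$. This cycle still satisfies the inequalities \eqref{ineq}, and it meets $P_\pi$ only in the $x$-rays. Thus $L(\iota a,v)=\pm L(a,\rho_0v)$.

It follows that the form on $H$ is unimodular and that $V=W^\perp$. So $H\to H_f$ is an isomorphism onto a direct summand. The ranks agree by \eqref{triple} and Lemma~\ref{mu}. Hence $H=H_f$, which proves (i) and (ii).

\emph{Step 4: the monodromy.} Since $t^N=1$ on $V$, the map $t^N-1$ factors through $\rho$. Let $a\in A_j$ be the class of a loop $\alpha$ in $F_j\setminus Y$ with winding number zero, and choose a branch of $\arg\psi$ on it. Transport gives loops $\alpha_\theta\subset F_\theta$, with $\alpha_{2\pi N}=\alpha$.

Over each point of $\alpha_\theta$, the fiber of $U_\theta$ is an annulus. In this annulus, join the point $x=\lambda e^{i\theta/N}$ to the point $y=\lambda e^{i\theta/D}$ by the path, linear in $\log x$, along which $\arg x$ goes from $\theta/N$ to $\arg\psi-\theta/D$. These paths sweep out a cylinder. Cap its two ends inside the two sections. As the sections are contractible, this defines a flat family of classes
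\[
u_\theta\in H_2(U_{F_\theta}\cup S_\theta)=H_3(P_\theta,P'_\theta),\qquad \rho u_0=\pm a .
\]
At $\theta=2\pi N$, the branch of $\arg\psi$ has increased by $2\pi Nv_j/m_j$. Each path has therefore gained $Nv_j/m_j-N/D-1$ full turns, and
\[
t^Nu_0-u_0=\pm(Nv_j/m_j-N/D-1)\,\iota a .
\]
With Proposition~\ref{sigma}(ii), this proves the formula in (iii).

The operator $\Theta$ is integral because $W$ is primitive and $\rho$ is onto. The lattices $H_f$ and $A$ have opposite signs, so $L(v,\iota a)=-L(\rho v,a)$. Since $(t^N-1)^2=0$, we have $(t^N-1)^*=-(t^N-1)$. Together these give $\Theta^*=\Theta$.
\end{proof}

\begin{remark}\label{integral}
Taking $N=D$ shows that $D\sigma$ is integral and self-adjoint.
\end{remark}

\section{Isometries for matched pairs}\label{arith}
Let $(g,\psi_1)$ and $(g,\psi_2)$ be matched. Choose $D$ as in Section~\ref{conic} for both pairs. By (d) we may take $D$ odd. We also require $D$ to be divisible by every odd prime which divides the numerator of a difference of two distinct eigenvalues of $\sigma_i$. We say that such a $D$ is \emph{suitable}. Put $N=D^2$, and let $H_1,H_2$ be the lattices of Theorem~\ref{structure}.

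\begin{theorem}\label{iso}
For every sufficiently large suitable $D$, the Seifert lattices $H_1\otimes B_D$ and $H_2\otimes B_D$ are isometric.
\end{theorem}

By Theorem~\ref{structure}, we may identify $T$, $C$ and $Q$ for the two pairs. We have $\Theta_i=\pm(D^2\sigma_i-D-1)$, with the same sign for both. By Remark~\ref{integral}, condition (d) and Proposition~\ref{sigma}:
\begin{itemize}
\item $\Theta_1\equiv\Theta_2\equiv\mp1\pmod D$;
\item the eigenvalues of $\Theta_1$ and $\Theta_2$ are odd integers, all of one sign;
\item $\det\Theta_1=\det\Theta_2$ on each eigenspace of $h$.
\end{itemize}

In this section a hat denotes the tensor product with $B_D$. Let $\omega$ be the isometry which acts as the monodromy on the factor $B_D$ and trivially on the other factor. A map $\phi:\wh H_1\to\wh H_2$ which respects the filtrations $\wh W\subset\wh V\subset\wh H_i$ induces maps $\phi_W$, $\phi_Q$, $\phi_A$ on the graded pieces $\wh A$, $\wh Q$, $\wh A$. Its adjoint induces $\phi_A^*$, $\phi_Q^*$, $\phi_W^*$.

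Over $\QQ$, the submodules $\wh W$ and $\wh V$ are the image and the kernel of $t^N-1$. So every isometry $\phi$ respects the filtrations. Moreover $\phi_Q$ is an isometry, $\phi_W=(\phi_A^*)^{-1}$, and $\beta=\phi_A$ is an equivariant automorphism with
\begin{equation}\label{beta}
\beta^*\Theta_2\beta=\Theta_1 .
\end{equation}
We use the same notation for maps $H_1\to H_2$. We call an equivariant automorphism \emph{special} if it has determinant $1$ on every eigenspace of $t$ for an eigenvalue other than $1$.

\begin{lemma}\label{lift}
Let $R$ be a field of characteristic zero, or $\ZZ_p$ with $p\nmid D$. Let $\alpha$ be an isometry of $\wh Q_R$, and let $\beta$ be an equivariant automorphism of $\wh A_R$ satisfying \eqref{beta}. If $R=\ZZ_2$, suppose that both commute with $\omega$. Then there is an isometry $\wh H_{1,R}\to\wh H_{2,R}$ with $\phi_Q=\alpha$ and $\phi_A=\beta$.
\end{lemma}

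\begin{proof}
The operator $t_s=t\bigl(1-(t^N-1)/N\bigr)$ satisfies $t_s^N=1$. By Maschke's theorem, both filtrations split compatibly with $t_s$ and $\omega$. With respect to such splittings put $\phi'=\operatorname{diag}((\beta^*)^{-1},\alpha,\beta)$. This map commutes with $t_s$. By \eqref{beta} it commutes with $t^N-1$, and hence with $t$.

The operator $X=\phi'^*\phi'-1$ is self-adjoint and vanishes on the graded pieces, so $X^3=0$. Put $\vartheta=1/2$, except that $\vartheta=(1-\omega)^{-1}$ if $R=\ZZ_2$. Then $\vartheta+\vartheta^*=1$, and $\vartheta$ commutes with $X$. The operator $\gamma=1+\vartheta(X-\vartheta\vartheta^*X^2)$ satisfies $\gamma^*\gamma=1+X$. Take $\phi=\phi'\gamma^{-1}$.
\end{proof}

\begin{lemma}\label{good}
Let $R=\QQ$, or $R=\ZZ_p$ with $p\nmid D$. There is an isometry $\wh H_{1,R}\to\wh H_{2,R}$ such that $\phi_Q=1$ and $\phi_A$ is special.
\end{lemma}

\begin{proof}
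By Lemma~\ref{lift}, it suffices to find a special isometry $\beta$ between the forms $L_i(u,v)=L(\Theta_iu,v)$ on $\wh A_R$, commuting with $\omega$ if $R=\ZZ_2$.

Let $R=\QQ$. For $e\mid D$, let $\wh A_e$ be the part of $\wh A_\QQ$ where the eigenvalues of $t$ have order $e$. On $\wh A_1$ both forms are symplectic, hence isometric. For $e>1$ we have $e\ge3$, and the forms correspond to hermitian forms over $\QQ(\zeta_e)$. These have the same rank and determinant. They have the same signatures, since $\pm\Theta_i$ has a self-adjoint square root over $\RR$. By Landherr's theorem \cite[Ch.~10]{Sch} they are isometric. The determinant of an isometry has norm $1$. We make it equal to $1$ by rescaling one vector of an orthogonal basis.

Let $R=\ZZ_p$, and let $\mathcal O=\ZZ_p[h,\omega]\subset\operatorname{End}\wh A_R$. This ring is a product of unramified extensions of $\ZZ_p$. Since $\omega-\omega^{-1}$ is a unit, the involution $*$ either exchanges a factor with another one or acts nontrivially on its residue field. The forms $L$, $L_1$, $L_2$ are traces of sesquilinear forms over $\mathcal O$, which become hermitian after multiplication by a common unit. Hermitian lattices over $\mathcal O$ have orthogonal bases, and unimodular ones are determined by their ranks over the factors \cite{Ja}.

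If $p=2$, then $L_1$ and $L_2$ are unimodular, so there is an $\mathcal O$-linear isometry $\beta$. If $p$ is odd, then the distinct eigenvalues of $\sigma_i$ remain distinct modulo $p$. So $(\wh A_R,L)$ is the orthogonal sum of the eigenmodules of $\sigma_i$, and these are unimodular. By Proposition~\ref{sigma}(ii), corresponding eigenmodules for $i=1,2$ have the same ranks. Hence some $\mathcal O$-linear isometry $\beta$ of $L$ satisfies $\beta\sigma_1=\sigma_2\beta$, and this implies \eqref{beta}.

In both cases $\det_{\mathcal O}\Theta_1=\det_{\mathcal O}\Theta_2$, so $\det_{\mathcal O}\beta$ has norm $1$. As before we arrange $\det_{\mathcal O}\beta=1$. Then $\beta$ is special.
\end{proof}

\begin{lemma}\label{bad}
Let $p\mid D$. There is an isometry $\wh H_1\otimes\ZZ_p\to\wh H_2\otimes\ZZ_p$ such that $\phi_A$ and $\phi_Q$ have determinant $1$ on every eigenspace of $t$. Moreover, $\phi_Q$ is unipotent modulo $p$, and it is the identity on the eigenspaces where $t^D\ne1$.
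\end{lemma}

\begin{proof}
We work over $\ZZ_p$. It suffices to construct an isometry $H_1\to H_2$ with these properties and to tensor it with the identity of $B_D$.

\emph{Splitting off $C$.} Choose a linear map $\kappa_i:E_i\to A$ with $\kappa_i\iota=1$. Define
\[
J_i:E_i\to T,\qquad J_i(u)=\sum_{l=0}^{N-1}t^l\bigl(\kappa_i(t^{-l}u)\otimes e_0\bigr).
\]
This map is equivariant and is the identity on $W$. It induces $X_i:C\to T/W$, and $u\mapsto u-J_i(u)$ induces an equivariant map $s_i:C\to V_i$. We have $V_i=s_i(C)\oplus T$.

Since $t^D=1$ on $E_i$, each value of $J_i$ has the form $(1+t^D+\dots+t^{N-D})w$ with $w\in T$. The product under $L$ of two such vectors is divisible by $N/D=D$. Hence
\begin{equation}\label{small}
X_i^*X_k\equiv0\pmod p\qquad(i,k\in\{1,2\}).
\end{equation}
In particular $s_i^*s_i=1+X_i^*X_i$ is invertible. Therefore $H_i=s_i(C)\oplus H'_i$, where $H_i'=s_i(C)^\perp\supset W$.

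\emph{An isomorphism of modules.} The map $v\mapsto L(\,\cdot\,,v)|_T$ identifies $H_i'/W$ with the dual $T^\vee$ of $T$. Choose a linear map $u_i:A\to H_i'$ such that $u_i(a)$ represents the functional which sends $a'\otimes e_0$ to $L(a',a)$ and vanishes on $A\otimes e_l$ for $l\ne0$. Then $\rho u_i(a)=a$, and
\[
H_i'=W\oplus\bigoplus_{l=0}^{N-1}t^lu_i(A),\qquad t^Nu_i(a)=u_i(a)+\iota\Theta_ia .
\]
Define $\phi':H_1\to H_2$ by
\[
\phi's_1=s_2,\qquad\phi't^lu_1=t^lu_2\quad(0\le l<N),\qquad\phi'\iota=\iota\Theta_2\Theta_1^{-1}.
\]
This is an equivariant isomorphism inducing the identity on $T^\vee$. It respects the filtrations, with $\phi'_A=1$ and $\phi'_W=\Theta_2\Theta_1^{-1}\equiv1\pmod p$.

Regard $X_i$ and $X_i^*$ as endomorphisms of $Q=C\perp T/W$. The images of $s_i(C)$ and $H_i'\cap V_i$ in $Q$ are the graphs of $-X_i$ and $X_i^*$. Therefore
\[
\phi'_Q=K_2K_1^{-1},\qquad K_i=1+X_i^*-X_i .
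\]
Let $\mathfrak a$ be the $\ZZ_p$-algebra without unit generated by the $X_i$ and $X_i^*$. We have $X_iX_k=X_i^*X_k^*=0$, so \eqref{small} gives $\mathfrak a^3\equiv0\pmod p$. Since $t^D=1$ on $C$, the algebra $\mathfrak a$ kills the eigenspaces where $t^D\ne1$. We have $\phi'_Q\in1+\mathfrak a$.

\emph{Correction to an isometry.} The operator $\phi'^*\phi'$ is unipotent modulo $p$ on the graded pieces, and hence on $H_1$. As $p$ is odd, the binomial series for $(\phi'^*\phi')^{-1/2}$ converges. Then $\phi=\phi'(\phi'^*\phi')^{-1/2}$ is an isometry, and $\phi_Q\in1+\mathfrak a$.

Fix an eigenspace of $t$. All the determinants below are congruent to $1$, so their square roots are unambiguous. We have $\det K_i=\det(1+X_i^*X_i)=\det K_i^*$. Hence $\det(\phi_Q'^*\phi_Q')=(\det\phi'_Q)^2$, and $\det\phi_Q=1$. Finally, $\phi_A=(\Theta_1^{-1}\Theta_2)^{-1/2}$ has determinant $1$.
\end{proof}

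\begin{proof}[Proof of Theorem~\ref{iso}]
For $e\mid D$, define $\wh Q_e$ in the same way as $\wh A_e$. The form on $\wh Q_1$ is symmetric. Using the form $L_1$ on $\wh A$, put
\[
G=\operatorname{Spin}(\wh Q_1)\times\operatorname{Sp}(\wh A_1)\times\prod_{1<e\mid D}\operatorname{SU}(\wh Q_e)\times\operatorname{SU}(\wh A_e).
\]

We claim that each $\QQ$-simple factor of $G$ has a noncompact group of real points. We have $\wh A=\pm H_{g+w^D}$, and $\wh Q$ contains $\pm H_{g+y^D+w^D}$. By (F3), the curve $g$ has the exponents $1$ and $\alpha_0<1/3$, where $\alpha_0\in D^{-1}\ZZ$.

For $1<e\mid D$ put $b=(e-1)/2e$. This number lies in $[1/3,1/2)$ and has denominator $e$. The function $g+w^D$ has the exponents $\alpha_0+k/D$ and $1+k/D$ for $0<k<D$. These include $b$ and $b+1$. For large $D$, the function $g+y^D+w^D$ has the exponents $1+b$ and $2+b$, both of the form $1+(k+l)/D$. It also has the exponents $1$ and $2$, of the form $\alpha_0+(k+l)/D$, each at least three times. The claim now follows from (F4).

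Let $\mathcal G$ be the algebraic group of isometries of $\wh H_1\otimes\QQ$. The homomorphism $\phi\mapsto(\phi_Q,\phi_A)$ has unipotent kernel. By Lemma~\ref{lift}, it maps $\mathcal G$ onto the product of the isometry groups of $\wh Q$ and $(\wh A,L_1)$. Let $\widetilde G$ be the fiber product of $\mathcal G$ and $G$ over this group. It is an extension of the simply connected semisimple group $G$ by a unipotent group. By the claim and the strong approximation theorem \cite[Proposition~7.1, Theorem~7.12]{PR}, $\widetilde G(\QQ)$ is dense in the group of finite adelic points.

Let $\phi_0$ be the rational isometry of Lemma~\ref{good}. For the almost all primes $p$ at which it is an isomorphism of lattices, put $\phi_p=\phi_0$. For the remaining primes take $\phi_p$ from Lemma~\ref{good} or Lemma~\ref{bad}.

Each $\phi_0^{-1}\phi_p$ lifts to $\widetilde G(\QQ_p)$. Indeed, its unitary components have determinant $1$. Its component on $\wh Q_1$ is trivial unless $p\mid D$. In that case the component is unipotent modulo $p$. Its binomial square root is then an isometry of determinant $1$, so its spinor norm is trivial.

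By density, there is $\gamma\in\widetilde G(\QQ)$ whose image lies in $\phi_0^{-1}\phi_p\operatorname{Aut}(\wh H_1\otimes\ZZ_p)$ for every $p$. The rational isometry $\phi_0\gamma$ maps $\wh H_1$ onto $\wh H_2$ at every prime, and hence over $\ZZ$.
\end{proof}

\section{Curves with many matched lines}\label{curves}
Let $a\ge3$ be odd and put $b=2a+1$. Let $r\ge1$, let $k_0,\dots,k_r$ be distinct non-negative integers, and put $k=\sum k_i$. Define
\[
\nu_i=(5a+1)k+(a^2-2a-1)k_i,\qquad \nu_i'=(5a+1)k-(a+1)k_i .
\]
These numbers are even. For an integer $\nu>\sum\nu_i$ put
\[
\ell_a=\nu+(a-1)(5a+1)k,\qquad\ell_b=\ell_a+2a(a+1)k,\qquad d_i=a\nu+(a+1)\nu_i .
\]
We choose $\nu$ such that
\begin{equation}\label{gcd}
\gcd(\nu,\nu_i)=\gcd(\ell_a,\,2abk\nu_i')=1\qquad(0\le i\le r).
\end{equation}
This excludes at most two residue classes modulo each of finitely many primes, and only one class modulo $2$. So such a $\nu$ exists.

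The numbers $\nu$, $\ell_a$, $\ell_b$, $d_i$ are odd. We have $\nu>(a^2+3a)k$, so
\[
d_i-\ell_b\ge(a-1)\nu-2a(a+1)k>0 .
\]
Let $K>\ell_b$ be an odd multiple of $ab$.

For $s\in\{a,b\}$, consider polynomials in $z$ and $\psi$ of the forms
\[
S_s=\psi-cz^s,\qquad R_s(e,m)=(\psi-cz^s)^e-z^{es+m-\ell_s},\qquad I=\psi^a-cz^b .
\]
In every product below, \emph{each factor has its own constant $c$}, and these constants are distinct positive integers. An exponent in square brackets denotes the number of factors of the given form. Put
\begin{align*}
\mathcal P(d)&=R_a(b,aK)\,R_a(2,aK)\,S_a^{[a-2]}\cdot R_b(2,abK)\,R_b(2,d)^{[a-1]},\\
\mathcal Q(d)&=R_b(a,bK)\,R_b(2,bK)\,S_b^{[a-2]}\cdot R_a(2,abK)\,R_a(2,d)^{[a-1]}\cdot I^{[a-1]}.
\end{align*}
Each of the two blocks has $a$ factors with index $a$ and $a$ factors with index $b$. In $\mathcal P$ these two groups have multiplicities $a+b$ and $2a$. In $\mathcal Q$ both have multiplicity $2a$. Thus $\mult\mathcal P=5a+1$ and $\mult\mathcal Q=a^2+3a$.

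In coordinates $(z,u)$, put $\psi_i=u-iz$. Let $g_i$ be the polynomial
\[
\mathcal Q(d_i)^{[k_i]}\prod_{l\ne i}\mathcal P(d_l)^{[k_l]}
\]
in the variables $z$ and $\psi=\psi_i$. It has tangent cone $\psi_i^{\nu_i}$. Its factors other than those of the form $I$ have total multiplicity $\nu_i'$. Let $g$ be the product of $g_0,\dots,g_r$ and of $\nu-\sum\nu_i$ further lines $\psi_{r+1},\psi_{r+2},\dots$. Then $\mult g=\nu$.

\begin{proposition}\label{matched}
The pairs $(g,\psi_0),\dots,(g,\psi_r)$ are admissible and matched.
\end{proposition}

\begin{proof}
The first blow-up gives a node with $m=\nu$. We describe the rest of the resolution in the direction of $\psi=\psi_i$. We say that an exceptional curve has \emph{type} $(m;v',v)$ if $g$, $z$, $\psi$ have orders $m$, $v'$, $v$ along it.

The Newton polygon of $g$ in $(z,\psi)$ has the normals $(1,1)$, $(a,b)$, $(1,a)$, $(1,b)$, in this order. The normal $(a,b)$ is absent if $k_i=0$. The orders of $g$ for the last three normals are
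\begin{align*}
a(\nu-\nu_i)+b\nu_i'+ab(a-1)k_i&=d_i,\\
(\nu-\nu_i)+a\nu_i'+b(a-1)k_i&=\ell_a,\\
\ell_a+2ak(b-a)&=\ell_b .
\end{align*}
A toric modification gives the first three rows of Table~\ref{tab}, and it resolves the factors $S_s$ and $I$.

Consider a factor $R_s(e,m)$. In the local coordinates $z$ and $\xi=\psi/z^s-c$, the function $g$ is a unit times
\[
z^{\ell_s}(\xi^e-z^{m-\ell_s}).
\]
If $e=2$, then $m-\ell_s$ is positive and even. We get one node, met by two branches. If $e\in\{a,b\}$, then $e$ divides $m$. Also $e$ is prime to $\ell_s$, by \eqref{gcd} and the congruence $\ell_b\equiv\ell_a\pmod{2a}$. So $e$ is prime to $m-\ell_s$, and we get one node, met by one branch and joined to one leaf. This gives the other rows.

\begin{table}[h]
\begin{tabular}{|l|l|c|}
\hline
origin & type & $\delta-2$\\
\hline
normal $(a,b)$ & $(d_i;a,b)$ & $(a-1)k_i$\\
normal $(1,a)$ & $(\ell_a;1,a)$ & $ak$\\
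normal $(1,b)$ & $(\ell_b;1,b)$ & $ak-1$\\
$R_s(2,m)$ & $(m;1,s)$ & $1$\\
$R_s(e,m)$, $e$ odd: node & $(em;e,es)$ & $1$\\
$R_s(e,m)$, $e$ odd: leaf & $(m;1,s)$ & $-1$\\
\hline
\end{tabular}
\caption{Nodes and leaves in the direction of $\psi_i$}\label{tab}
\end{table}

Along all these curves, $\psi_l$ with $l\ne i$ has the same order as $z$. Conditions (a) and (d) are now visible from the table. Condition (c) holds with $(m_{j_0},v_{j_0})=(\ell_b,b)$ for every $i$.

A chain between two nodes corresponds to a vertex of one of the Newton polygons used above. The greatest common divisor of adjacent multiplicities on the chain is that of the coordinates of the vertex. These divisors are
\[
\gcd(\nu,\nu_i),\quad\gcd(\ell_a,\nu_i'),\quad\gcd(\ell_a,2ak),\quad\gcd(\ell_s,e).
\]
All are equal to $1$, which proves (b).

It remains to compare the $\Delta(g,\psi_i)$. The difference $\Delta(g,\psi_i)-\Delta(g,z)$ is the sum of $(\delta-2)([m,v]-[m,v'])$ over Table~\ref{tab}. The second and third rows do not depend on $i$. We distribute the other rows among the blocks, assigning $a-1$ units of the first row to each block $\mathcal Q(d_i)$.

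In $\mathcal P(d)$, the leaf of $R_a(b,aK)$ cancels the node of $R_a(2,aK)$. There remain the types $(abK;b,ab)$ and $(abK;1,b)$, and $a-1$ times the type $(d;1,b)$.

In $\mathcal Q(d)$, where $d=d_i$, the leaf of $R_b(a,bK)$ cancels the node of $R_b(2,bK)$. There remain the types $(abK;a,ab)$ and $(abK;1,a)$, and $a-1$ times each of the types $(d;1,a)$ and $(d;a,b)$.

In both cases the contribution of the block is
\[
[abK,ab]-[abK,1]+(a-1)\bigl([d,b]-[d,1]\bigr).
\]
For each $l$, every $g_i$ contains exactly $k_l$ blocks with parameter $d_l$. Hence $\Delta(g,\psi_i)$ does not depend on $i$.
\end{proof}

\section{Multiplicities}\label{mults}
Let $g(z,u)$ be as in Section~\ref{curves}. Let $D>2\nu$ be sufficiently large and suitable for the pairs $(g,\psi_i)$. For $n\ge4$ and $0\le i\le r$ put
\begin{equation}\label{fi}
f_i=g(z,\,iz+xy)+x^{D^2}+y^D+w_1^D+\dots+w_{n-3}^D .
\end{equation}

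\begin{theorem}\label{family}
The polynomials $f_0,\dots,f_r$ have isolated singularities of the same topological type, and $\mult f_i=\nu+\nu_i$.
\end{theorem}

\begin{proof}
The first term of \eqref{fi} arises from $g$ by the substitution $\psi_i=xy$. So the singularities are isolated by Lemma~\ref{mu}. Their Seifert lattices are isometric by Proposition~\ref{matched}, Theorem~\ref{iso} and (F1). By (F2) they have the same topological type.

The order of $g(z,iz+xy)$ is the weighted order of $g$ when $z$ has weight $1$ and $\psi_i$ has weight $2$. Since $a>2$ and $b>2a$, the lowest term of each factor of $g_i$ is its pure power of $\psi_i$. So $g_i$ contributes $2\nu_i$. The other factors are transversal to $\psi_i=0$ and contribute $\nu-\nu_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Take $a=3$ and $k_i=i$. Then $\mult f_i=\nu+16k+2i$ for $0\le i\le r$.

(ii) Take $r=1$, $k_0=0$, $k_1=1$ and $a\equiv3\pmod{286}$. Then $\nu_0=\nu_0'=5a+1$, $\nu_1=a^2+3a$ and $\nu_1'=4a$. Put
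\[
\nu=\nu_0+\nu_1+1=a^2+8a+2,\qquad\text{so that}\quad\ell_a=6a^2+4a+1 .
\]
We check \eqref{gcd}. We have $25\nu\equiv11\pmod{5a+1}$, $\nu\equiv2\pmod a$ and $\nu\equiv-13\pmod{a+3}$. By the choice of $a$, the number $\nu$ is prime to $\nu_0$ and $\nu_1$. Further, $\ell_a\equiv1\pmod{2a}$, $2\ell_a\equiv1\pmod b$ and $\ell_a\equiv\nu\pmod{5a+1}$. So \eqref{gcd} holds.

Theorem~\ref{family} now gives
\[
\mult f_0=a^2+13a+3,\qquad\mult f_1=2a^2+11a+2 .
\]
The ratio tends to $2$ as $a\to\infty$.
\end{proof}

\begin{remark}
By \cite{Mc} and \cite{BP}, the germs $f_0,\dots,f_r$ have pairwise different embedded contact types, and no two of them are joined by a $\mu$-constant family.
\end{remark}

\section{An example}\label{ex}
In the proof of Theorem~\ref{main}(ii), let $a=3$. Then $b=7$, $\nu=35$, $\ell_3=67$, $\ell_7=91$ and $d_1=177$. With $K=105$, and allowing factors of different index to share a constant, the two blocks are
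\begin{align*}
\mathcal P={}&\bigl((\psi-z^3)^7-z^{269}\bigr)\bigl((\psi-2z^3)^2-z^{254}\bigr)(\psi-3z^3)\\
&\cdot\bigl((\psi-z^7)^2-z^{2128}\bigr)\bigl((\psi-2z^7)^2-z^{100}\bigr)\bigl((\psi-3z^7)^2-z^{100}\bigr),\\
\mathcal Q={}&\bigl((\psi-z^7)^3-z^{665}\bigr)\bigl((\psi-2z^7)^2-z^{658}\bigr)(\psi-3z^7)\\
&\cdot\bigl((\psi-z^3)^2-z^{2144}\bigr)\bigl((\psi-2z^3)^2-z^{116}\bigr)\bigl((\psi-3z^3)^2-z^{116}\bigr)\\
&\cdot(\psi^3-z^7)(\psi^3-2z^7).
\end{align*}
The shared constants do not affect the resolution, since the factors concerned meet different exceptional curves. Put
\[
g=(u-2z)\cdot\mathcal P|_{\psi=u}\cdot\mathcal Q|_{\psi=u-z}.
\]
For both $\psi=u$ and $\psi=u-z$ one finds
\begin{align*}
\Delta={}&[35,1]+3[67,1]+3[67,3]+2[91,1]+2[91,7]\\
&+2[177,1]+2[177,3]+2[177,7]\\
&+[2205,1]+[2205,3]+[2205,7]+[2205,21].
\end{align*}
Hence, for every sufficiently large and sufficiently divisible odd $D$, the polynomials
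\[
g(z,xy)+x^{D^2}+y^D+w^D\qquad\text{and}\qquad g(z,z+xy)+x^{D^2}+y^D+w^D
\]
have the same topological type. Their multiplicities are $51$ and $53$.

\end{document}
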